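\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hd}{\mathbb{H}^d}
\newcommand{\E}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cc}{\mathsf{c}}
\newcommand{\mm}{\mathsf{m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\BR}{m^{\mathrm{BR}}}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Leb}{Leb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Radon measures invariant under unipotent flows]{On Radon measures invariant under unipotent flows on hyperbolic manifolds with Fuchsian ends}
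\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma<\SO^+(d,1)$, $d\ge3$, be an arithmetic convex cocompact group with Fuchsian ends, and let $U$ be a connected unipotent subgroup of dimension at least two. We show that every $U$-invariant ergodic Radon measure on $\SO^+(d,1)/\Gamma$ is either carried by a closed $U$-orbit, or is a translate of the Burger--Roblin measure of a closed orbit of a reductive subgroup. The same holds for one-parameter unipotent flows when the boundary of the convex core has a wide collar. This is an infinite volume form of Ratner's measure classification theorem, and it answers a question of Lee and Oh in these cases.
\end{abstract}

\maketitle

\section{Introduction and Statement of Results}

Let $\Gamma$ be a torsion-free convex cocompact subgroup of $G=\SO^+(d,1)$, where $d\geq 3$. We say that $\Gamma$ has \emph{Fuchsian ends} if the convex core of the associated hyperbolic manifold has non-empty interior and totally geodesic (possibly empty) boundary. Our subject is the locally finite measures on $G/\Gamma$ that are invariant under a connected unipotent subgroup $U$, which need not be horospherical.

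Finite $U$-invariant ergodic measures are homogeneous, by Ratner's theorem \cite{Ratner}. In infinite volume the natural invariant measures are infinite, and the existing classification theorems concern mostly horospherical groups. For Zariski dense convex cocompact $\Gamma$, Burger \cite{Burger}, Roblin \cite{Roblin} and Winter \cite{Winter} showed that there is only one recurrent horospherically invariant Radon measure up to scale, the Burger--Roblin measure. Following Ledrappier and Sarig \cite{LS,Sarig}, Landesberg and Lindenstrauss \cite{LL} treated a large class of geometrically infinite groups, by combining an idea of Ratner with Hochman's ratio ergodic theorem. Later work covers finitely generated Kleinian groups \cite{Landesberg} and Anosov groups \cite{LLLO,CK}. Some hypothesis on $\Gamma$ is needed \cite{DFLM}.

For smaller unipotent groups the topological theory is well developed. When $\Gamma$ has Fuchsian ends, orbit closures were classified by McMullen, Mohammadi and Oh \cite{MMO1,MMO2} for $d=3$, and by Lee and Oh \cite{LO} for all $d$. On the measurable side, Mohammadi and Oh \cite{MO} and Maucourant and Schapira \cite{MS} proved that the Burger--Roblin measure is $U$-ergodic once the critical exponent exceeds the codimension of $U$ in the horospherical group. Miller \cite{Miller} recently classified the Radon measures invariant under the semisimple groups $\SO^+(j,1)$, on the set of planes that meet the interior of the core. Lee and Oh \cite[\S1]{LO} asked whether every $U$-ergodic Radon measure on the non-wandering set is the Burger--Roblin measure of a closed orbit. Our main result gives the following answer. We call $\Gamma$ \emph{arithmetic} if, up to conjugation and finite index, it lies in $\SO(q,\cO_F)$, where $q$ is a form of signature $(d,1)$ over a totally real field $F$ whose other conjugates are definite.

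\begin{cor}\label{cor:arith}
Let $\Gamma$ be an arithmetic convex cocompact group with Fuchsian ends, and let $U<G$ be a connected unipotent subgroup with $\dim U\ge2$. Let $\mu$ be a $U$-invariant ergodic Radon measure on $G/\Gamma$. Then one of the following holds:
\begin{enumerate}
\item $\mu$ is carried by a single closed $U$-orbit.
\item $\mu$ is proportional to a translate of the Burger--Roblin measure of a closed orbit of a reductive subgroup.
\end{enumerate}
\end{cor}

One-parameter flows are covered under an additional geometric condition, which can be met in every dimension.

\begin{cor}\label{cor:all}
For every $d\ge3$ there are Zariski dense convex cocompact subgroups $\Gamma<G$ of infinite covolume for which the conclusion of Corollary~\ref{cor:arith} holds for every non-trivial connected unipotent subgroup of $G$.
\end{cor}

The difficulty in running Ratner's argument is that two nearby orbits drift apart at one particular scale. At that scale, almost all of their returns to a compact set may occur where the drift vanishes. Scales at which this does not happen are called windows. Mohammadi and Oh \cite{MO} produced windows for the Burger--Roblin measure, but we need them for an unknown measure. We obtain them by showing that a $U$-orbit which keeps away from closed orbits returns to a compact set at exactly the generic polynomial rate. The rigidity argument is used twice. Applied to an auxiliary measure of extremal growth, it yields the sharp upper bound for this rate, with weights, and from this we derive the sharp lower bound. It is then applied to $\mu$ itself.

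\subsection{Statement of the Main Results}

Put $n=d-1$, and let $G$ act by M\"obius maps on $\Hd=\R^n\times(0,\infty)$ and on $S^n=\R^n\cup\{\infty\}$. Let $o=(0,1)$. The following subgroups will be used:
\begin{itemize}
\item $A=\{a_t\}$, where $a_t(z)=e^tz$.
\item $N\cong\R^n$, the translations. We let $z\in N$ act by $w\mapsto w-z$.
\item $M=\SO(n)$, the rotations.
\item $H(U)\cong\SO^+(k+1,1)$, the smallest simple subgroup containing $A$ and a given $k$-dimensional subspace $U\subseteq N$.
\end{itemize}
Every connected unipotent subgroup is conjugate to a subspace of $N$. Let $\Lambda$ be the limit set of $\Gamma$ and $\delta$ its dimension. For $x=g\Gamma$ put $\Lambda_x=g\Lambda$, and let
\[ \E=\{x:\infty\in\Lambda_x\},\qquad \Omega=\{x:0,\infty\in\Lambda_x\}. \]

Suppose $L=H(\widehat U)C$, where $C$ is a compact connected group centralizing $H(\widehat U)$, and $Lx$ is a closed orbit whose stabilizer is Zariski dense in $L$. The stabilizer projects to a convex cocompact subgroup $\bar\Gamma$ of $H(\widehat U)$. As in \cite{LO}, $\BR_{Lx}$ denotes the $C$-invariant lift to $Lx$ of the Burger--Roblin measure of $H(\widehat U)/\bar\Gamma$. If $\Gamma$ has Fuchsian ends, this measure is ergodic under every non-trivial subspace $U\subseteq\widehat U$ \cite{LO}.

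\begin{dfn}
A round sphere $S\subsetneq S^n$ of positive dimension is \emph{special} if it is the smallest sphere containing the limit set of its stabilizer in $\Gamma$. The group $\Gamma$ has \emph{property} (P) if, for every special $S$, the geodesic subspaces bounded by the spheres in $\Gamma S$ form a locally finite collection in $\Hd$.
\end{dfn}

Let $r_\Gamma\in(0,\infty]$ be the least distance between two boundary hyperplanes of the convex hull of $\Lambda$.

\begin{thm}\label{thm:main}
Let $\Gamma$ be a convex cocompact group with Fuchsian ends and property \textup{(P)}. Let $U\neq\{0\}$ be a subspace of $N$, and assume that $\dim U\ge2$ or $r_\Gamma\ge10$. Let $\mu$ be a $U$-invariant ergodic Radon measure on $G/\Gamma$. Then one of the following holds:
\begin{enumerate}
\item $\mu$ is carried by a closed $U$-orbit outside $\E$.
\item $\mu$ is proportional to $v.\BR_{Lx}$, where $v\in N$ and $Lx$ is a closed orbit as above with $U\subseteq\widehat U\subseteq N$.
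\end{enumerate}
\end{thm}

We do not settle the question of Lee and Oh for groups without property (P), or when $\dim U=1$ and $r_\Gamma<10$.

\subsection{Structure of the Paper}
Section~\ref{sec:prelim} contains the geometric estimates. Section~\ref{sec:special} proves additional invariance in the special case of measures of maximal growth. Sections~\ref{sec:upper} and~\ref{sec:lower} establish the upper and lower bounds on growth, and Section~\ref{sec:proof} completes the proof of Theorem~\ref{thm:main}. The corollaries are deduced in Section~\ref{sec:cons}.

\section{Returns of Unipotent Orbits}\label{sec:prelim}

Through Section~\ref{sec:lower} we assume the hypotheses of Theorem~\ref{thm:main}, with $k=\dim U<n$. Let $V=U^\perp$, and let $B(r)$ and $B_N(r)$ be the closed balls about $0$ in $U$ and $N$. We fix a right-invariant Riemannian metric on $G$ with $\dist(z,e)\le|z|$ for $z\in N$. Implied constants may depend on $\Gamma$ and on data fixed beforehand, but never on the point or the time. The sets
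\[ K_r=\{x\in\E:\dist(0,\Lambda_x)\le r\},\qquad K=K_1, \]
are compact, exhaust $\E$, and satisfy $a_tK_r=K_{e^tr}$.

\subsection{Thickness}
For $x\in\E$ the components of $\R^n\smallsetminus\Lambda_x$ are round balls or half-spaces, which we call \emph{holes}. Suppose two holes cut a line in intervals of lengths $l_1\le l_2$. A computation in $\mathbb H^2$ shows that the distance between the intervals is at least $\tau l_1$, where $\tau=\cosh(r_\Gamma/2)-1$. The next lemma quantifies the thick recurrence of \cite{MMO1,LO}.

\begin{lemma}\label{lem:thick}
There is $\vartheta\in(0,1)$, with $\vartheta>1/2$ if $r_\Gamma\ge10$, such that for all $y\in\Omega$ and $t\ge0$ the set $\Lambda_y\cap B(1)$ contains $\gtrsim e^{(k-1+\vartheta)t}$ points that are $e^{-t}$-separated. This also holds for $k=n$.
\end{lemma}

\begin{proof}
Let $k=1$. Since $0\in\Lambda_y$, no hole meets both sides of $0$. Hence, for a small $\lambda$ depending on $\tau$, one of the intervals $\pm[3\lambda,1/2]$ meets $\Lambda_y$. We get two $3\lambda$-separated points of $\Lambda_y$ whose $\lambda$-neighborhoods lie in $[-1,1]$. Repeating this in each neighborhood gives $\vartheta=\log2/\log(1/\lambda)$.

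If $r_\Gamma\ge10$ then $\tau>72$, and we take $\lambda=1/36$. In one of the intervals $\pm[0,1]$, every closed subinterval of length $\lambda$ meets $\Lambda_y$. This gives nine points in place of two, so $\vartheta=\log9/\log36>1/2$.

For general $k$ and a small $c>0$, at most one hole meeting $B(c)$ has a trace on $U$ of diameter $\ge1/4$. This hole is convex and misses $0$, so it misses a ball of radius $c/2$ in $B(c)$. Every line of $U$ through this ball meets $\Lambda_y\cap B(1/2)$. Apply the case $k=1$ to an $e^{-t}$-separated family of parallel lines.
\end{proof}

The $\delta$-dimensional Hausdorff measure $\nu_x$ on $\Lambda_x\cap\R^n$ satisfies $\nu_x(z+B_N(r))\asymp r^\delta$ for all $x\in\E$, $z\in\Lambda_x\cap\R^n$ and $r>0$ \cite{Sullivan}. Thus the case $k=n$ gives $\delta\ge n-1+\vartheta$. Put $\kappa_0=\min(1,k/2)$ and $\sigma=\delta-(n-k)$. The assumption that $k\ge2$ or $r_\Gamma\ge10$ is used only to fix a number $\kappa$ with
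\begin{equation}\label{eq:kappa}
1-\vartheta<\kappa<\kappa_0,\qquad\text{so that}\qquad k-\kappa<k-1+\vartheta\le\sigma .
\end{equation}
The same $\kappa$ serves for all subspaces containing $U$.

\subsection{Spheres}
Let $\mathcal P$ be the space of polynomials $p(z)=p_2|z|^2+2\langle p_1,z\rangle+p_0$, with the form $q(p)=|p_1|^2-p_0p_2$. This is the standard representation of $G$, with
\[ (zp)(w)=p(w+z),\qquad (a_tp)(w)=e^tp(e^{-t}w). \]
We use the seminorm $\|p\|=\max(|p_2|,|\pr_Up_1|,|p_0|)$, which measures the restriction of $p$ to $U$. For $u\in U$,
\[ \|a_tp\|\le e^{|t|}\|p\|,\qquad \|up\|\le(1+|u|)^2\|p\|,\qquad \|a_tup\|\ge e^t|p(u)|. \]
The sublevel sets of $|p|$ in $U$ are slabs, balls or round shells. Computing their volumes gives, for $\|p\|=1$,
\begin{equation}\label{eq:sublevel}
\Leb\{u\in B(R):|p(u)|\le\eta\}\lesssim_R\eta^{\kappa_0}.
\end{equation}

For a sphere $S$, let $S^\perp\subset\mathcal P$ be the positive definite space of polynomials defining it. Put $\|S\|=\max\{\|p\|:p\in S^\perp,\ q(p)=1\}$. By \eqref{eq:sublevel}, for $0<\kappa'<\kappa_0$,
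\begin{equation}\label{eq:contract}
\int_{B(R)}\|a_tuS\|^{-\kappa'}du\lesssim_{R,\kappa'} e^{-\kappa't}\|S\|^{-\kappa'} .
\end{equation}
The function $s\mapsto\|a_{-s}S\|$ has the form $\max(c_2e^s,c_1,c_0e^{-s})$. We call $S$ \emph{parallel to $U$} if $c_2=c_1=0$, that is, if $S\smallsetminus\{\infty\}$ is a $U$-invariant affine subspace.

A point $g\Gamma\in\E$ is \emph{singular} if $gS$ is parallel to $U$ for some special $S$. Boundaries of holes come from special spheres, and a hole containing $U$ is a half-space with boundary parallel to $U$. So the $U$-orbit of a non-singular point meets $\Omega$.

There are countably many special spheres. By a \emph{family} $\cS$ we mean a finite union of $\Gamma$-orbits of special spheres that includes the boundaries of all components of $S^n\smallsetminus\Lambda$. For $x=g\Gamma$ put $\cS_x=g\cS$ and
\[ \Delta_\cS(x)=\min\bigl(1,\min_{S\in\cS_x}\|S\|\bigr),\qquad f_\cS=\Delta_\cS^{-\kappa}. \]
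We often omit the subscript. The spheres with $\|S\|\le R$ form a compact set. Hence property (P) gives
\begin{equation}\label{eq:finite}
\#\{S\in\cS_x:\|S\|\le R\}\lesssim_{r,R}1\qquad(x\in K_r).
\end{equation}

\begin{lemma}\label{lem:cross}
If $y\in\E$ and $\dist(0,\Lambda_y)<\Delta_\cS(y)/8$, then $\Lambda_y$ meets $B(1/2)$.
\end{lemma}

\begin{proof}
Otherwise $B(1/2)$ lies in a hole $\{p>0\}$ with $q(p)=1$ and $p_2\le0$. Then $p_0\le2\dist(0,\Lambda_y)$, and positivity on $B(1/2)$ gives $|p_2|/4+|\pr_Up_1|\le p_0$. So $\|p\|\le8\dist(0,\Lambda_y)$, a contradiction.
\end{proof}

\subsection{Weights}
A \emph{potential} is a bounded Lipschitz function $\psi\le0$ on $G/\Gamma$ that depends only on the unoriented tangent line of the geodesic. Put $\Psi_t(x)=\int_0^t\psi(a_{-s}x)\,ds$. This is the integral of $\psi$ along a geodesic segment, and it changes by $O(1)$ when the endpoints move by $O(1)$ in $\Hd$. For $z\in N$ define
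\begin{equation}\label{eq:cocycle}
\cc(x,zx)=\lim_{s\to\infty}e^{\Psi_s(zx)-\Psi_s(x)}=\exp\bigl(\Psi_t(zx)-\Psi_t(x)+O(e^{-t}|z|)\bigr).
\end{equation}
Thus $|\log\cc(x,zx)|\lesssim\log(2+|z|)$. The group $N$ acts on Radon measures by
\[ (T_z\mu)(\varphi)=\int\varphi(zx)\,\cc(x,zx)\,d\mu(x). \]
We call $\mu$ \emph{$U$-conformal} if $T_u\mu=\mu$ for all $u\in U$. For $\psi=0$ this means $U$-invariant.

For $y\in\E$ and $E\subset U$ define measures and their masses by
\[ \zeta^E_{y,t}(\varphi)=\int_{e^tE}\varphi(ua_ty)\,e^{\Psi_t(ua_ty)}du,\qquad \zeta_{y,t}=\zeta^{B(1)}_{y,t},\qquad Z_t(y)=\zeta_{y,t}(K). \]
So $Z_t(a_{-t}x)$ is the weighted time that $B(e^t)x$ spends in $K$. The \emph{maximal growth rate} is
\[ \beta(U,\psi)=\inf\{b>k-\kappa:\ \text{for some family }\cS,\ Z_t(y)\lesssim e^{bt}f_\cS(y)\text{ for all }y\in\E,\ t\ge0\}. \]
The function $f$ changes by a bounded factor under bounded elements of $AU$. Hence our upper bounds persist when $K$ and $B(1)$ are enlarged by bounded factors. For the same reason they apply to sums over uniformly separated sets in place of integrals. We use both facts freely.

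The next estimate says that $f$ is a Margulis function, in the spirit of \cite{EMM,MOiso}.

\begin{lemma}\label{lem:margulis}
Let $E\subseteq B(1)$, and let $E_j$ be its $e^{-j}$-neighborhood. Then
\begin{equation}\label{eq:margulis}
\zeta^E_{y,t}(1_Kf)\lesssim e^{(k-\kappa)t}f(y)+\sum_{j=0}^{\lfloor t\rfloor}e^{(k-\kappa)(t-j)}\zeta^{E_j}_{y,j}(K_2).
\end{equation}
In particular:
\begin{enumerate}
\item[(a)] If $b>\beta(U,\psi)$ and $\cS$ is large enough, then $\zeta_{y,t}(1_Kf)\lesssim e^{bt}f(y)$.
\item[(b)] If $\|p\|=1$ and $|p|\lesssim e^{-t}$ on $E$, then $\zeta^E_{y,t}(1_Kf)\lesssim e^{(k-\kappa)t}f(y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $u\in E$ with $a_tuy\in K$. Then $f(a_tuy)\le1+\sum\|a_tuS\|^{-\kappa}$, summed over the $S\in\cS_y$ with $\|a_tuS\|\le1$. The contribution of $1$ is bounded by the term $j=\lfloor t\rfloor$.

To each pair $(u,S)$ attach the least integer $j\ge0$ with $\|a_juS\|\le e$. If $j\ge1$ then $\|a_juS\|\ge1$. Tile $U$ by cubes of diameter $e^{-j}$. For $u'$ in the cube containing $u$, the point $a_ju'y$ lies in $K_2$, and
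\[ \Psi_t(a_tu'y)\le\Psi_j(a_ju'y)=\Psi_j(a_juy)+O(1). \]
By \eqref{eq:finite}, only $O(1)$ spheres have index $j$ at some point of this cube. By \eqref{eq:contract}, the mean of $\|a_tu'S\|^{-\kappa}$ over the cube is $\lesssim e^{-\kappa(t-j)}$ if $j\ge1$, and $\lesssim e^{-\kappa t}f(y)$ if $j=0$. Summing gives \eqref{eq:margulis}.

Part (a) is immediate. In (b) we have $|p|\lesssim e^{-j}$ on $E_j$, so $\zeta^{E_j}_{y,j}(K_2)\lesssim e^{(k-\kappa_0)j}$ by \eqref{eq:sublevel}.
\end{proof}

For integers $0\le s_0<s$, let $E_\rho(s_0,s)$ be the set of $x\in K$ such that for each integer $j\in(s_0,s)$ some $S\in\cS_x$ satisfies $\|a_{-j}S\|<\rho\le\|a_{-s}S\|$.

\begin{lemma}\label{lem:excursion}
If $\rho$ is small enough in terms of $\cS$, then for every $x$ the set $Y=\{u\in B(2e^s):ux\in E_\rho(s_0,s)\}$ is covered by $O(e^{(k-\kappa)(s-s_0)})$ balls of radius $e^{s_0}$.
\end{lemma}

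\begin{proof}
Fix $\kappa'\in(\kappa,\kappa_0)$. Let $F_j(u)$ be the supremum of $\|a_{-j}uS\|^{-\kappa'}$ over the $S\in\cS_x$ with $\|a_{-s}S\|\ge\rho/9$. On $Y$ we have $F_s\lesssim\rho^{-\kappa'}$, and $F_j>\rho^{-\kappa'}$ for $s_0<j<s$. Let $\Sigma_j$ be the sum of $F_j$ over a maximal $e^j$-separated subset of $Y$.

Let $\ell$ be an integer with $4e^\ell\rho\le1$, and let $j-\ell>s_0$. If $u\in Y$, a sphere realizing $F_{j-\ell}$ at a point of $Y\cap(u+B(e^j))$ has $\|a_{-j}uS\|\le1$. There are $O(1)$ such spheres. So \eqref{eq:contract} gives $\Sigma_{j-\ell}\le Ce^{(k-\kappa')\ell}\Sigma_j$, with $C$ independent of $\ell$ and $\rho$. Choose $\ell$ with $C\le e^{(\kappa'-\kappa)\ell}$, and iterate.
\end{proof}

Estimates along orbits become estimates of measure as follows.

\begin{lemma}\label{lem:transport}
Let $\mu$ be $U$-conformal and $E\subseteq K$. Suppose that for all $x\in E$,
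\[ \int_{B(2e^s)}1_E(ux)e^{\Psi_s(ux)}du\le A_1\qquad\text{and}\qquad Z_s(a_{-s}x)\ge A_2. \]
Then $\mu(E)\lesssim(A_1/A_2)\,\mu(K)$.
\end{lemma}

\begin{proof}
By \eqref{eq:cocycle} and conformality,
\begin{align*}
A_2\,\mu(E)&\lesssim\int_E\int_{B(e^s)}1_K(ux)e^{\Psi_s(x)}\cc(x,ux)\,du\,d\mu(x)\\
&=\int_K\int_{B(e^s)}1_E(ux)e^{\Psi_s(ux)}du\,d\mu(x).
\end{align*}
The last inner integral is at most $A_1$.
\end{proof}

\section{A Special Case: Measures of Maximal Growth}\label{sec:special}

A $U$-conformal Radon measure decomposes into ergodic $U$-conformal Radon measures \cite{GS}. We write $\mu_x$ for the component of $x$, chosen to be a $U$-invariant Borel function of $x$. Since $\Gamma$ has no parabolic elements, $U$ acts freely. As in \cite{LL}, we rely on the following theorem.

\begin{thm}[Hochman \cite{Hochman}]\label{thm:ratio}
Let $\lambda$ be an ergodic $U$-conformal Radon measure, and let $\varphi_1,\varphi_2\in L^1(\lambda)$ with $\lambda(\varphi_2)\ne0$. Then for $\lambda$-a.e.\ $x$,
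\[ \frac{\int_{B(R)}\varphi_1(ux)\cc(x,ux)\,du}{\int_{B(R)}\varphi_2(ux)\cc(x,ux)\,du}\ \xrightarrow[R\to\infty]{}\ \frac{\lambda(\varphi_1)}{\lambda(\varphi_2)}. \]
\end{thm}

Call $x$ \emph{generic} for $\lambda$ if this holds for all continuous compactly supported functions. In that case $vx$ is generic for $T_v\lambda$, for every $v\in V$. In this section the times $s$ and $t$ are integers.

\begin{prop}[Special case]\label{prop:core}
Let $\mu$ be a $U$-conformal Radon measure on $\E$ for which almost every point is non-singular. Let $\beta\ge\beta(U,\psi)$ with $\beta>k-\kappa$, and assume:
\begin{enumerate}
\item[(G1)] $\liminf_s\frac1s\log Z_s(a_{-s}x)>k-\kappa$ for a.e.\ $x\in K$.
\item[(G2)] For every $\eps>0$ there is a family $\cS$ such that, for a.e.\ $x\in K$ and every $\rho>0$, we have $Z_s(a_{-s}x)\ge e^{(\beta-\eps)s}$ for all large $s$ with $\Delta_\cS(a_{-s}x)\ge\rho$.
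\end{enumerate}
Then almost every ergodic component of $\mu$ is conformal for some subspace of dimension $k+1$ containing $U$.
\end{prop}

We keep these hypotheses throughout the section and put $b_0=\beta-(k-\kappa)>0$. Non-singular orbits meet $\Omega$, so $\mu_x(K)>0$ almost everywhere.

\subsection{Most scales are windows}

\begin{lemma}\label{lem:slow}
For a.e.\ $x\in K$ we have $Z_s(a_{-s}x)\ge e^{\beta s-o(s)}$, and $\log f_\cS(a_{-s}x)=o(s)$ for every family $\cS$.
\end{lemma}

\begin{proof}
Fix $\theta\in(0,1)$ and put $\eps=b_0\theta/4$. Let $\cS$ be any family so large that (G2) holds and $Z_t\lesssim e^{(\beta+\eps)t}f$. Let $\rho$ range over small positive rationals, and put $R_\rho(x)=\{s\geq 0:\Delta(a_{-s}x)\ge\rho\}$.

We first show that, for a.e.\ $x$, the set $R_\rho(x)$ is infinite for some $\rho$. By (G1), Lemmas~\ref{lem:excursion} and~\ref{lem:transport}, and Borel--Cantelli, for each $\rho$ and $s_0$ almost every $x$ lies in only finitely many of the sets $E_\rho(s_0,s)$. Let such an $x$ be non-singular. By \eqref{eq:finite}, only finitely many $S\in\cS_x$ have $\lim_s\|a_{-s}S\|<1$, and these limits are positive. Take $\rho$ smaller than all of them. Then each set $I_S=\{j\ge0:\|a_{-j}S\|<\rho\}$ is a finite interval.

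Suppose these intervals cover all $j>s_0$. Given $j_1>s_0$, choose one interval through each $j\in(s_0,j_1]$, and let $s-1$ be the largest point of their union. The chosen intervals cover $(s_0,s)$ and omit $s$, so $x\in E_\rho(s_0,s)$. Since $s>j_1$ and $j_1$ is arbitrary, this is a contradiction.

Next let $s-s_0\ge\theta s$. Let $E$ be the set of $x\in K$ for which $s_0$ and $s$ are consecutive elements of $R_\rho(x)$ and $Z_s(a_{-s}x)\ge e^{(\beta-\eps)s}$. Then $E\subseteq E_\rho(s_0,s)$. Each ball in Lemma~\ref{lem:excursion} that contains a return to $E$ carries weighted time $\lesssim_\rho e^{(\beta+\eps)s_0}$. So Lemma~\ref{lem:transport} gives
\[ \mu(E)\lesssim_\rho e^{2\eps s-b_0(s-s_0)}\le e^{-2\eps s}. \]
These bounds are summable over $s_0$ and $s$. By (G2), for a.e.\ $x$ there is therefore a $\rho$ such that $R_\rho(x)$ meets $[(1-\theta)s,s]$ for all large $s$. Hence $\log f(a_{-s}x)\le\theta s+O(1)$ and
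\[ \log Z_s(a_{-s}x)\ge(\beta-\eps)(1-\theta)s-\theta s\sup|\psi|. \]
Now let $\theta\to0$.
\end{proof}

Let $\mm_x$ be the measure $1_K(ux)\cc(x,ux)\,du$ on $U$. We call $s$ an \emph{$\eta$-window} for $x$ if, whenever $\|p\|=1$,
\[ \mm_x\{u\in B(e^s):|p(e^{-s}u)|\ge\eta\}\ge\eta\,\mm_x(B(4e^s)). \]

\begin{lemma}\label{lem:window}
For every $\theta>0$ and every sufficiently large integer $\ell$ there is $\eta>0$ with the following property. For a.e.\ $x\in K$ and all large $J$, at most $\theta J$ of the numbers $\ell,2\ell,\dots,J\ell$ fail to be $\eta$-windows for $x$.
\end{lemma}

\begin{proof}
Call $j$ \emph{steep} for $x$ if $\mm_x(B(e^{(j-1)\ell}))\le2\eta\,\mm_x(B(4e^{j\ell}))$. The measure $\mm_x$ is non-zero and grows at most polynomially. So the steep indices have upper density $\lesssim\ell/\log(1/2\eta)$. Given $\ell$, choose $\eta\le e^{-\ell}$ so that this density is less than $\theta/2$. Call $j$ \emph{flat} for $x$ if it is not steep and $j\ell$ is not an $\eta$-window.

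Consider the points $u$, in a given ball of radius $e^{j\ell}/4$, such that $j$ is flat for $ux$. Among them choose $u_0$ for which $\mm_x(u_0+B(4e^{j\ell}))$ is at most twice its infimum. Let $p$ be a polynomial showing that $j\ell$ is not a window for $u_0x$. For any other such $u$, the ball $u+B(e^{(j-1)\ell})$ lies in $u_0+B(e^{j\ell})$ and has mass greater than $\eta\,\mm_x(u_0+B(4e^{j\ell}))$. It must therefore meet the set where $|p(e^{-j\ell}(\,\cdot-u_0))|<\eta$. Consequently
\begin{equation}\label{eq:flat}
|p(e^{-j\ell}(u-u_0))|\lesssim e^{-\ell}\quad\text{for all these }u.
\end{equation}

Put $\eps=b_0\theta/12$, and take $\cS$ as in Lemma~\ref{lem:margulis}(a) for $b=\beta+\eps$. For $I\subseteq\{1,\dots,J\}$ with $|I|\ge\theta J/2$, let $E_I$ be the set of $x\in K$ for which every $j\in I$ is flat and
\[ f(a_{-J\ell}x)\le e^{\eps J\ell},\qquad Z_{J\ell}(a_{-J\ell}x)\ge e^{(\beta-\eps)J\ell}. \]
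Fix $x\in E_I$. Let $Y_j$ be a maximal $e^{j\ell}/4$-separated subset of $\{u\in B(2e^{J\ell}):ux\in E_I\}$, and put
\[ \Sigma_j=\sum_{u\in Y_j}f(a_{-j\ell}ux)\,e^{\Psi_{J\ell}(ux)-\Psi_{j\ell}(ux)}. \]
Then $\Sigma_J\lesssim e^{\eps J\ell}$. Lemma~\ref{lem:margulis}(a) gives $\Sigma_{j-1}\le Ce^{(\beta+\eps)\ell}\Sigma_j$ for all $j$. For $j\in I$, \eqref{eq:flat} and Lemma~\ref{lem:margulis}(b) give $\Sigma_{j-1}\le Ce^{(k-\kappa)\ell}\Sigma_j$. Here $C$ does not depend on $\ell$. Lemma~\ref{lem:transport} now yields
\[ \mu(E_I)\lesssim C^Je^{3\eps J\ell-b_0\theta J\ell/2}=C^Je^{-3\eps J\ell}. \]
If $e^{3\eps\ell}>2C$, this is summable over $I$ and $J$. Lemma~\ref{lem:slow} completes the proof.
\end{proof}

\subsection{Shearing}
For an ergodic component $\lambda$, let $V(\lambda)$ be the closed group of those $v\in V$ for which $T_v\lambda$ is proportional to $\lambda$. We shall derive a contradiction from the following assumption, in which $0<\eps_0<1/2$:
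\begin{equation}\label{eq:discrete}
V(\mu_x)\cap B_N(\eps_0)=\{0\}\quad\text{for a.e.\ }x.
\end{equation}

Let $\Pi$ be the $q$-orthogonal projection of $\mathcal P$ onto $(U\cup\{\infty\})^\perp$. It commutes with $AU$. The matrix $\Pi(g)=g^{-1}\Pi g$ encodes the sphere $g^{-1}(U\cup\{\infty\})$. We write $|\cdot|$ for the operator norm. The next lemma is a form of Ratner's polynomial divergence argument \cite{Ratner}.

\begin{lemma}\label{lem:shear}
Assume \eqref{eq:discrete}. There is $\eps_1>0$ such that for all $\eta,\iota>0$ one can find $\eps_2>0$ and a compact set $X_2\subseteq K$, with $\mu(K\smallsetminus X_2)<\iota$, having the following property. Suppose that $x,hx\in X_2$, that $s\ge1/\eps_2$ is an $\eta$-window for $x$, and that $h$ and $\tilde h=a_{-s}ha_s$ are within $\eps_2$ of $e$. Then
\[ e^s|\Pi(\tilde h)-\Pi|\notin[\iota,\eps_1]. \]
\end{lemma}

\begin{proof}
Choose $C_1$ so that $\mu_x(K_2)<C_1\mu_x(K)$ outside a subset of $K$ of measure $\iota/2$. Let $\eta'$ be much smaller than $\eta/C_1$. By Lusin's theorem there is a compact set $X_1\subseteq K_2$, of almost full measure in $K_2$, on which $x\mapsto\mu_x$ is continuous, \eqref{eq:discrete} holds, and $x$ is generic for $\mu_x$. By Markov's inequality, Theorem~\ref{thm:ratio} and Egorov's theorem, we may choose $X_1$ and then $X_2\subseteq X_1\cap K$ so that, uniformly for $x\in X_2$ and large $R$,
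\begin{equation}\label{eq:uniform}
\begin{aligned}
\int_{B(R)}1_{K_2\smallsetminus X_1}(ux)\cc(x,ux)\,du&\le\eta'\,\mm_x(B(R)),\\
\int_{B(R)}1_{K_2}(ux)\cc(x,ux)\,du&\le C_1\,\mm_x(B(R)).
\end{aligned}
\end{equation}

Suppose no $\eps_2$ works. We get a sequence of triples $(x,h,s)$, whose index we suppress, with $s\to\infty$ and $h,\tilde h\to e$. Put $y=hx$. In coordinates adapted to $U\oplus V$, the sphere $\tilde h^{-1}(U\cup\{\infty\})$ has equations
\[ z_j=e^{-s}p^{(j)}(z)\quad(j>k),\qquad p^{(j)}\in\ker\Pi,\qquad \max_j\|p^{(j)}\|\asymp e^s|\Pi(\tilde h)-\Pi|. \]
After passing to a subsequence, the restrictions of the $p^{(j)}$ to $U$ converge to the coordinates of a non-zero map $r:U\to V$. If $\eps_1$ is small in terms of $\eps_0$, then $|r|\le\eps_0$ on $B(4)$.

Over $B(4e^s)$, the sphere $h^{-1}(U\cup\{\infty\})$ thus contains the graph of a function $v(u)=r(e^{-s}u)+o(1)$. Put $u'=h(u+v(u))\in U$. The derivative of $h$ on $B_N(5e^s)$ tends uniformly to the identity. So the same is true of the derivative of $u\mapsto u'$. Moreover the M\"obius map $h_u(w)=h(w+u+v(u))-u'$ and its conjugate $a_{-s}h_ua_s$ both tend to $e$, uniformly in $u$. We obtain
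\[ u'y=h_u\,v(u)\,ux,\qquad \cc(y,u'y)\asymp\cc(x,ux), \]
where the second relation follows from \eqref{eq:cocycle}, with constants depending only on $\psi$. In particular, if one of the points $ux$ and $u'y$ lies in $K$, the other lies in $K_2$.

By \eqref{eq:uniform}, the set of $u\in B(e^s)$ with $ux\notin X_1$ has $\mm_x$-measure at most $\eta'\mm_x(B(e^s))$. The set with $u'y\notin X_1$ has $\mm_x$-measure
\[ \lesssim\eta'\,\mm_y(B(2e^s))\lesssim\eta'C_1\,\mm_x(B(4e^s)). \]
Apply the window property to a non-zero coordinate of $r$. We find $u\in B(e^s)$ such that $ux,u'y\in X_1$ and $|r(e^{-s}u)|$ is bounded below along the sequence. In the limit we get points $x_\infty$ and $vx_\infty$ of $X_1$, with $v\in V$ and $0<|v|\le\eps_0$. Since $h\to e$, continuity on $X_1$ gives
\[ \mu_{x_\infty}=\lim\mu_x=\lim\mu_y=\mu_{vx_\infty}. \]
So $vx_\infty$ is generic both for $\mu_{x_\infty}$ and for $T_v\mu_{x_\infty}$. This contradicts \eqref{eq:discrete}.
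\end{proof}

\subsection{Counting planes}
Fix a bounded Borel set of representatives for $K$ in $G$. For $x\in K$, let $g_s(x)$ be the representative of $a_{-s}x$, and define $\gamma_s(x)\in\Gamma$ by $g_s(x)=a_{-s}g_0(x)\gamma_s(x)$. Partition $K$ according to the cube, in a grid of side $e^{-s}$, that contains the matrix $\Pi(g_s(x))$. We call the parts \emph{$s$-cells}, and write $Q_s(x)$ for the $s$-cell of $x$.

\begin{lemma}\label{lem:cells}
Assume \eqref{eq:discrete}. Then $\mu(Q_s(x))\ge e^{-o(s)}$ for a.e.\ $x\in K$.
\end{lemma}

\begin{proof}
Fix $\theta>0$. Choose $\ell\ge1/\theta$ and $\eta$ as in Lemma~\ref{lem:window}, and a family with $Z_t\lesssim e^{(\beta+\theta)t}f$. Take $X_2$ from Lemma~\ref{lem:shear} with $\iota<\eps_1e^{-3\ell}/4$. Shrink $X_2$ slightly so that Lemmas~\ref{lem:slow} and~\ref{lem:window} hold uniformly on it. Let $t$ be large. The constants in $O(\theta)$ below depend only on $d$.

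\smallskip
\emph{Step 1: for each $\gamma$, the set $\{x\in X_2:\gamma_t(x)=\gamma\}$ meets at most $e^{O(\theta)t}$ of the $t$-cells.}

Split this set into $O(2^{t/\ell})$ pieces. On each piece we require the set of windows in $\ell\Z\cap[1,t]$ to be constant, and $g_0(x)$ to be very close to a fixed $g_*=g_0(x_*)$, with $x_*$ in the piece. For $x,x'$ in one piece, $h=g_0(x')g_0(x)^{-1}$ is close to $e$ and $a_{-t}ha_t$ is bounded. So the component of $h$ in the horospherical group opposite to $N$ is $O(e^{-t})$. Hence there is $s_0\ge1/\eps_2$, independent of $t$, such that $a_{-s}ha_s$ is as close to $e$ as we wish for $0\le s\le t-s_0$. Put
\[ \Phi_s(x)=e^s\,(a_{-s}g_*)\,\Pi(g_0(x))\,(a_{-s}g_*)^{-1}. \]
For these $s$, the quantity $|\Phi_s(x')-\Phi_s(x)|$ is within a factor $2$ of $e^s|\Pi(a_{-s}ha_s)-\Pi|$. Also $\Phi_{s+\ell}$ is an $e^{3\ell}$-Lipschitz function of $\Phi_s$.

Let $s\in\ell\Z\cap[s_0,t-s_0]$, and consider a subset of the piece on which $\Phi_s$ has diameter at most $\eps_1/2$. If $s$ is a window, Lemma~\ref{lem:shear} shows that this diameter is at most $2\iota$. Then $\Phi_{s+\ell}$ has diameter at most $\eps_1/2$ on the same subset. If $s$ is not a window, we achieve this by splitting the subset into $e^{O(\ell)}$ parts. The second case occurs at most $\theta t/\ell$ times. Finally, a set on which $\Phi_t$ has bounded diameter meets $O(1)$ of the $t$-cells.

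\smallskip
\emph{Step 2.} Put $s=\lfloor t/2\rfloor$ and $w(\gamma)=\exp\int_o^{\gamma o}\psi$, so that $w(\gamma_t(x))\asymp e^{\Psi_t(x)}$. \emph{For every $s$-cell $Q$,}
\[ \sum_{\gamma\in\gamma_t(Q\cap X_2)}w(\gamma)\le e^{(\beta+O(\theta))t}. \]

Fix $x\in Q\cap X_2$ and put $g=g_s(x)$. For $x'\in Q$, the element $h=g_s(x')g^{-1}$ is bounded and $|\Pi(h)-\Pi|\lesssim e^{-s}$. So $h$ is within $O(e^{-s})$ of the stabilizer of the geodesic subspace $U\times(0,\infty)$. The orbit points
\[ g\gamma_s(x')^{-1}o\qquad\text{and}\qquad g\gamma_s(x')^{-1}\gamma_t(x')o \]
determine $\gamma_t(x')$, and they are within $O(1)$ of $h^{-1}a_{\mp s}o$. Hence they are within $O(1)$ of $U\times(0,\infty)$, at distance $s+O(1)$ from $o$, and the segment joining them passes within $O(1)$ of $o$. As $\psi$ does not depend on orientation, our sum is
\[ \lesssim\Bigl(\sum_{\omega}\exp\int_o^\omega\psi\Bigr)^2, \]
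where $\omega$ runs over all points of $g\Gamma o$ with the first two of these properties.

The segment from $o$ to $\omega$ rises to within $O(1)$ of some $a_jo$, with $0\le j\le s$, and then descends for time $s-j+O(1)$. Since $\psi\le0$, we may discard the rising part. The descending parts are counted by $Z_{s-j}(a_{-s-j}x)$, with $K$ and $B(1)$ enlarged by bounded factors. So the sum over $\omega$ is
\[ \lesssim\sum_{j=0}^s e^{(\beta+\theta)(s-j)}f(a_{-s-j}x)\le e^{(\beta+O(\theta))s}, \]
by Lemma~\ref{lem:slow}.

\smallskip
\emph{Step 3.} Partition $X_2$ into atoms according to the triple $(Q_s(x),\gamma_t(x),Q_t(x))$. For an atom $D$, let $w(D)$ be the value of $w(\gamma_t(x))$ on $D$. By Steps 1 and 2, the atoms inside an $s$-cell have total weight at most $e^{(\beta+O(\theta))t}$. So, outside a set of measure $O(e^{-\theta t})$, the atom $D$ of $x$ satisfies
\begin{equation}\label{eq:kraft}
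\mu(D)\ge w(D)\,e^{-(\beta+O(\theta))t}\,\mu(Q_s(x)).
\end{equation}

If $x'\in D$, $u\in B(e^t)$ and $ux'\in K$, then $\Pi(g_t(ux'))$ is conjugate to $\Pi(g_t(x'))$ by an element of a fixed finite symmetric subset of $\Gamma$. This defines a symmetric adjacency relation of bounded degree on $t$-cells. Thus $ux'$ lies in the union $Q_t^+(x)$ of the cells adjacent to $Q_t(x)$. Outside a further set of measure $O(e^{-\theta t})$ we have $\mu(Q_t^+(x))\le e^{\theta t}\mu(Q_t(x))$.

Since $\gamma_t$ is constant on $D$, the set $\{u\in B(e^t):ux''\in D\}$ has measure $O(1)$ for every $x''\in K$. Conformality and Lemma~\ref{lem:slow} now give
\begin{align*}
\mu(D)\,\frac{e^{(\beta-\theta)t}}{w(D)}&\lesssim\int_D\mm_{x'}(B(e^t))\,d\mu(x')\\
&=\int_K\Leb\{u\in B(e^t):ux''\in D\}\,d\mu(x'')\lesssim\mu(Q^+_t(x)).
\end{align*}
Combine this with \eqref{eq:kraft} and Borel--Cantelli. For a.e.\ $x\in X_2$ and all large $t$,
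\[ \mu(Q_t(x))\ge e^{-O(\theta)t}\mu(Q_{\lfloor t/2\rfloor}(x)). \]
Iterating gives $\liminf_t\frac1t\log\mu(Q_t(x))\ge-O(\theta)$. Let $\mu(K\smallsetminus X_2)\to0$, and then $\theta\to0$.
\end{proof}

The next step is a closing lemma, of the kind used in \cite{EMV}.

\begin{lemma}\label{lem:closing}
If $\mu(Q_s(x))\ge e^{-o(s)}$ for a.e.\ $x\in K$, then a.e.\ $x\in K$ is singular.
\end{lemma}

\begin{proof}
Fix a small $\theta>0$, to be specified in terms of $\Gamma$. Put $\eps=b_0\theta/10$ and $t=\lfloor(1+\theta)s\rfloor$, and take a family with $Z_s\lesssim e^{(\beta+\eps)s}f$. Let
\[ Y_s(x)=\{u\in B(4e^t):ux\in Q_s(x)\}. \]
Let $E$ be the set of $x\in K$ such that $Y_s(x)$ is covered by $e^{(k-\kappa)\theta s}$ balls of radius $e^s$, and
\[ \mu(Q_s(x))\ge e^{-\eps s},\qquad f(a_{-s}x)\le e^{\eps s},\qquad Z_t(a_{-t}x)\ge e^{(\beta-\eps)t}. \]
Only $O(e^{\eps s})$ cells meet $E$. So Lemma~\ref{lem:transport} applies at time $t$ with
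\[ A_1\lesssim e^{\eps s}\cdot e^{(k-\kappa)\theta s}\cdot e^{(\beta+2\eps)s}, \]
and gives $\mu(E)\lesssim e^{-5\eps s}$. Hence, for a.e.\ $x$ and all large $s$, the set $Y_s(x)$ contains $e^{(k-\kappa)\theta s}$ points that are $e^s$-separated. Fix such an $x$ and put $g=g_s(x)$.

For each of these points $u$ we have $g_s(ux)=(e^{-s}u)\,g\gamma$ with $\gamma\in\Gamma$. This produces a set $F_s\subset\Gamma$ of cardinality $\gtrsim e^{(k-\kappa)\theta s}$. The points $\gamma o$, $\gamma\in F_s$, lie in a ball of radius $\theta s+O(1)$, and
\begin{equation}\label{eq:almost}
|\gamma|\lesssim e^{2\theta s},\qquad |\gamma\Pi(g)-\Pi(g)\gamma|\lesssim e^{2\theta s-s}.
\end{equation}

Let $\Gamma'$ be generated by $F_s$ together with any other elements of $\Gamma$ satisfying \eqref{eq:almost}. Let $S$ be the smallest sphere containing its limit set. We claim that, for large $s$,
\begin{equation}\label{eq:claim}
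\dim S=k\qquad\text{and}\qquad\|gS\|\lesssim e^{-s/2}.
\end{equation}
Project the points $\gamma o$ to the geodesic subspace bounded by $S$. The images lie in one $\Gamma'$-orbit, so they are uniformly separated, and they lie in a ball of radius $\theta s+O(1)$. Comparing volumes gives $\dim S\ge k$, because $k-\kappa>k-1$. In particular $\Gamma'$ is non-elementary.

The double of the convex core is a closed hyperbolic manifold of dimension at least three. By local rigidity \cite{Weil}, the matrices of $\Gamma$ in a suitable basis have entries in a number field. The generators of $\Gamma'$ have word length $O(\theta s)$ in $\Gamma$. So the linear system $T\gamma=\gamma T$, with $\gamma$ ranging over these generators, has coefficients of logarithmic height $O(\theta s)$. By Liouville's inequality, its non-zero minors have absolute value at least $e^{-O(\theta s)}$. If $\theta$ is small enough, Cramer's rule and \eqref{eq:almost} give an exact solution $T$ with $|T-\Pi(g)|\le e^{-s/2}$.

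Let $\langle S\rangle\subseteq\mathcal P$ be the orthogonal complement of $S^\perp$. The matrix $T$ preserves the attracting eigenline of any non-trivial element of $\Gamma'$, and has the same eigenvalue on all $\Gamma'$-translates of this line. These translates span $\langle S\rangle$, so $T$ acts on $\langle S\rangle$ as a scalar $\lambda$. For a unit null vector $p\in\langle S\rangle$ we have
\[ |\lambda|\,|(1-\Pi(g))p|=|(1-\Pi(g))(T-\Pi(g))p|\lesssim e^{-s/2}. \]
Also $|(1-\Pi(g))p|\gtrsim1$, since $g$ is bounded and the image of $\Pi$ is positive definite. Therefore $\Pi(g)$ is $O(e^{-s/2})$ on $\langle S\rangle$. The kernel of $\Pi(g)$ has dimension $k+2$, and \eqref{eq:claim} follows.

Let $S_s=a_sg_s(x)S$, where $S$ is the sphere obtained from $F_s$ alone. We have $g_{s+1}(x)=a_{-1}g\gamma'$ with $\gamma'$ bounded, and $\gamma'F_{s+1}\gamma'^{-1}$ also satisfies \eqref{eq:almost}. Applying \eqref{eq:claim} to the group generated by this set and $F_s$, we see that $S_s$ and $S_{s+1}$ lie in a common $k$-sphere. So $S_s$ is eventually a fixed sphere $S_\infty$. It is the image under $g_0(x)$ of a special sphere, and $\|a_{-s}S_\infty\|\to0$. Thus $S_\infty$ is parallel to $U$, and $x$ is singular.
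\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:core}]
Suppose $V(\mu_x)$ is discrete on a set of positive measure. Then \eqref{eq:discrete} holds for the restriction of $\mu$ to some $U$-invariant set of positive measure. This restriction satisfies the hypotheses of the proposition, so Lemmas~\ref{lem:cells} and~\ref{lem:closing} give a contradiction. Hence almost every component $\lambda$ admits a unit vector $v\in V$ and a number $\chi\ge0$ with $T_{rv}\lambda=e^{-\chi r}\lambda$ for all $r\in\R$.

Suppose $\chi>0$, and let $D_R=\{u+rv:u\in B(R^2),\ R\le r\le2R\}$. If $z\in\Lambda_x$, then $z'x\in K$ for all $z'$ within distance $1$ of $z$. The polynomial bounds on $\cc$ therefore give
\[ \lambda\{x\in K:\Lambda_x\cap D_R\ne\emptyset\}\lesssim R^{O(1)}e^{-\chi R}\lambda(K). \]
So for $\lambda$-a.e.\ $x\in K$ and some integer $R_0$, the connected set $\bigcup_{R\in\Z,\,R\ge R_0}D_R$ lies in a hole. This hole is a half-space. It contains $Rv+B(R^2)$ for all large integers $R$, so its boundary is parallel to $U$. Then $x$ is singular, which is excluded for almost every $\lambda$. Hence $\chi=0$.
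\end{proof}

\section{The Upper Bound on Growth}\label{sec:upper}

Let $Z_t^N$ be defined as $Z_t$, with $N$ in place of $U$. The pressure of $\psi$ is
\[ P(\psi)=\limsup_{t\to\infty}\frac1t\log\sup_{y\in\E}Z^N_t(y). \]
The regularity of $\nu_x$ gives $P(0)=\delta$.

\begin{prop}\label{prop:upper}
For every potential, $\beta(U,\psi)\le\max\bigl(k-\kappa,\ P(\psi)-(n-k)\bigr)$. In particular $\beta(U,0)\le\sigma$.
\end{prop}

This is an analogue for limit sets of Furstenberg's slicing conjecture, which was proved by Shmerkin \cite{Shmerkin} and Wu \cite{Wu}; see also \cite{Austin}. We derive it from Proposition~\ref{prop:core}, using a variant of Patterson's construction \cite{Patterson}.

\begin{proof}
As $\psi$ is $M$-invariant, $\beta_k=\beta(U,\psi)$ depends only on $k$. We have $\beta_n\le\max(n-\kappa,P(\psi))$, so it suffices to show that $\beta_k+1\le\beta_{k+1}$. Since $\beta_{k+1}\ge k+1-\kappa$, we may assume that $\beta=\beta_k>k-\kappa$.

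For a measure $\lambda$ put $\lambda^{(s)}(\varphi)=e^{-ks}\int\varphi(a_{-s}x)e^{-\Psi_s(x)}d\lambda(x)$. Then $\zeta_{y,t+s}^{(s)}=\zeta_{y,t}$. If $\lambda$ is $U$-conformal, \eqref{eq:cocycle} gives
\begin{equation}\label{eq:unfold}
\lambda(E)\asymp\int_{K_2}\zeta_{y,s}(E)\,d\lambda^{(s)}(y)\qquad(E\subseteq K),
\end{equation}
with constants that do not depend on $\lambda$.

\smallskip
\emph{An extremal measure.} Let $\eps_i\to0$. Choose increasing families $\cS_i$, exhausting the special spheres, with $Z_t\lesssim_i e^{(\beta+\eps_i/2)t}f_{\cS_i}$. By the definition of $\beta$ there are $y_i\in\E$ and $t_i$, with $\eps_it_i\to\infty$, such that $Z_{t_i}(y_i)\ge e^{(\beta-\eps_i/2)t_i}f_{\cS_i}(y_i)$. Define
\[ \lambda_i=\int_0^\infty\omega_i(t)\int_Ue^{-|u|}\,\zeta_{uy_i,t}\,du\,dt,\qquad\omega_i(t)=e^{-\beta t-\eps_i|t-t_i|}. \]
Then $\lambda_i(K)<\infty$. The range $t\in[t_i-1,t_i]$ shows that
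\[ \lambda_i(K)\gtrsim e^{-\eps_it_i/2}f_{\cS_i}(y_i). \]
Any fixed bounded range of $t$ contributes total mass $O(e^{-\eps_it_i})$, which is $o(\lambda_i(K))$. Hence, for fixed $s\ge0$ and bounded $\varphi\ge0$,
\[ \lambda_i^{(s)}(\varphi)=e^{-\beta s+O(\eps_is)}\lambda_i(\varphi)+o(\lambda_i(K)). \]
Taking $\varphi=1_K$ gives $\lambda_i(K_r)\lesssim_r\lambda_i(K)$. So a subsequence of $\lambda_i/\lambda_i(K)$ converges to a non-zero Radon measure $\mu$ on $\E$ with $\mu^{(s)}=e^{-\beta s}\mu$. For fixed $u_0\in U$, applying $T_{u_0}$ multiplies the inner integral in $\lambda_i$ by a density $1+O(e^{-t})$. Therefore $\mu$ is $U$-conformal.

Fix a family $\cS$, and integrate \eqref{eq:margulis} using $\omega_i(t)\le\omega_i(j)e^{-(\beta-\eps_i)(t-j)}$ for $t\geq j$. For large $i$ we get
\[ \lambda_i(1_Kf_\cS)\lesssim e^{-\eps_it_i}f_\cS(y_i)+\lambda_i(K_6)\lesssim\lambda_i(K). \]
So $f_\cS$ is $\mu$-integrable on $K_{1/2}$, and hence, by scaling, on every $K_r$.

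\smallskip
\emph{The hypotheses of Proposition~\ref{prop:core}.} Let $E$ be the set of $x\in K$ such that some $S\in\cS_x$ with $\|S\|\le R$ is parallel to $U$. If $\zeta_{y,s}(E)>0$, then $f(y)\gtrsim_R e^{\kappa s}$. Thus $\zeta_{y,s}(E)\lesssim_R e^{(k-\kappa)s}f(y)$, and \eqref{eq:unfold} gives $\mu(E)\lesssim e^{(k-\kappa-\beta)s}\to0$. So almost every point is non-singular.

Now let $E=\{x\in K:Z_s(a_{-s}x)\le e^{(\beta-\eps)s}\}$. Then $\zeta_{y,s}(E)\lesssim e^{(\beta-\eps)s}$, so $\mu(E)\lesssim e^{-\eps s}$. Both (G1) and (G2) follow by Borel--Cantelli.

\smallskip
\emph{Conclusion.} By Proposition~\ref{prop:core}, almost every component $\lambda$ of $\mu$ is conformal for some $\widehat U\supset U$ of dimension $k+1$. Apply \eqref{eq:unfold} to $\widehat U$; the normalization of $\lambda^{(s)}$ changes by the factor $e^{-s}$. The function $f_\cS$ can only decrease when $U$ is replaced by $\widehat U$. So for every $b>\beta_{k+1}$ there is a family $\cS$ with
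\[ \lambda(K)\lesssim e^{(b-1)s}\lambda^{(s)}(1_{K_2}f_\cS). \]
By $M$-invariance, the family and the constant do not depend on $\widehat U$. Integrating over $\lambda$ gives $\mu(K)\lesssim e^{(b-1-\beta)s}$ for all $s\ge0$. Hence $b\ge\beta+1$.
\end{proof}

\section{The Lower Bound on Growth}\label{sec:lower}

\begin{prop}\label{prop:lower}
Let $\psi=0$. For every $\eps>0$ there is a family $\cS$ such that, for every $\rho>0$ and all sufficiently large $t$,
\[ Z_t(y)\ge e^{(\sigma-\eps)t}\qquad\text{whenever } y\in\E,\ \ \Delta_\cS(y)\ge\rho,\ \ \Lambda_y\cap B(1/2)\ne\emptyset. \]
\end{prop}

We first show that most translates of $U$ meet $\Lambda_y$ in many points. We then show that a random sequence of magnifications of a single slice is usually of this kind. The proposition is trivial if $\Lambda=S^n$, so we assume that there are holes. Let $\Delta_0$ be the function $\Delta_\cS$ for the family consisting only of their boundaries.

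\subsection{Most parallel slices are large}

We use a consequence of the exponential mixing of the frame flow \cite{SW}, which follows from \cite[Theorem~1.4]{TW}. There are $c>0$ and $r\in\mathbb N$ such that, for smooth $F\ge0$ supported in a fixed compact set, $x\in\Omega$ and $R\ge1$,
\begin{equation}\label{eq:mixing}
\int_{B_N(R)}F(zx)\,dz\lesssim R^\delta\bigl(\BR(F)+R^{-c}\|F\|_{C^r}\bigr).
\end{equation}
Here $\BR$ is the Burger--Roblin measure, which is an $M$-invariant Radon measure on $\E$.

Fix a smooth function $\varphi\ge0$ on $\R^n$ that is positive exactly on the interior of $B_N(3)$. For self-similar measures, analogues of the next lemma appear in \cite{ARW,JS}, and the density point argument is also used in \cite{JS}.

\begin{lemma}\label{lem:proj}
For $x\in\Omega$ the measure $(\pr_V)_*(\varphi\nu_x)$ has a density $\varrho_x$, and $x\mapsto\varrho_x$ is continuous from $\Omega$ to $L^1(V)$. Moreover $\varrho_x>0$ almost everywhere on $\pr_V(\Lambda_x\cap B_N(2))$.
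\end{lemma}

\begin{proof}
Let $\chi_j$ be a smooth compactly supported probability density on $V$, rescaled to size $e^{-j}$. Put
\[ D_j(\varphi,x)=\|(\pr_V)_*(\varphi\nu_x)*(\chi_{j+1}-\chi_j)\|_{L^1}. \]
Let $\varphi_0$ be a smooth radial probability density supported in $B_N(1)$, and let $F_l=D_l(\varphi_0,\cdot)$. This is a function on $\E$ supported in $K$. Choose $c'\in(0,1)$ with $n-k+2c'<\delta$, and note that $|\hat\chi_{l+1}-\hat\chi_l|\lesssim(e^{-l}|\xi|)^{c'}$. As in the Fourier proof of Marstrand's projection theorem \cite{Mattila},
\[ \int_MF_l(mx)^2dm\lesssim e^{-2c'l}\int_{\R^n}|\widehat{\varphi_0\nu_x}(\xi)|^2|\xi|^{2c'-k}d\xi\lesssim e^{-2c'l}. \]
The last integral is a multiple of the $(n-k+2c')$-energy of $\varphi_0\nu_x$, which is uniformly bounded. Hence $\BR(F_l)\lesssim e^{-c'l}$.

Since $\nu_{hx}=h_*(|h'|^\delta\nu_x)$, the function $F_l$ is $O(e^l)$-Lipschitz. It therefore has a smooth non-negative majorant on $G/\Gamma$, with fixed compact support, $C^r$-norm $e^{O(l)}$ and $\BR$-integral $O(e^{-c'l})$.

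Replacing $\varphi$ by $\varphi*e^{ni}\varphi_0(e^i\,\cdot)$ changes $\varphi\nu_x$ by $O(e^{-i})$ in total variation. Rescaling each piece of this convolution and using \eqref{eq:mixing}, we get
\[ D_{i+l}(\varphi,x)\lesssim e^{-i}+e^{-\delta i}\int_{B_N(3e^i)}F_l(za_ix)\,dz\lesssim e^{-i}+e^{-c'l}+e^{-ci+O(l)}. \]
Take $l$ to be a small fixed proportion of $j=i+l$. Then $D_j(\varphi,x)$ decays exponentially in $j$, uniformly in $x$. This proves the first assertion.

In particular the $\varrho_x$ are uniformly integrable, so the sets $\{\varrho_x>0\}$ have measure bounded below. Apply this to $a_tzx$, where $z\in\Lambda_x\cap B_N(2)$ and $t\to\infty$. It shows that $\{\varrho_x>0\}$ has positive lower density at $\pr_Vz$. The second assertion follows from Lebesgue's density theorem.
\end{proof}

\begin{lemma}\label{lem:most}
For every $\iota>0$ there are $\eta,\rho'>0$ such that the following holds for all $x\in\Omega$ and $t\ge0$. For all $v\in\pr_V(\Lambda_x\cap B_N(2))$ outside a set of measure at most $\iota$, the slice $\Lambda_x\cap B_N(3)\cap(U+v)$ contains $\eta e^{\sigma t}$ points $z$ that are $e^{-t}$-separated and satisfy $\Delta_0(a_tzx)\ge\rho'$.
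\end{lemma}

\begin{proof}
Let $Y$ be the exceptional set, and let $\Lambda'=\{z\in\Lambda_x\cap B_N(3):\Delta_0(a_tzx)\ge\rho'\}$. Cover $\Lambda_x\cap B_N(3)$ by $O(e^{\delta t})$ grid cubes $Q$ of side $e^{-t}$. In each cube, the points excluded from $\Lambda'$ lie within $O(\rho'e^{-t})$ of $O(1)$ hyperspheres. So their total $\nu_x$-measure is $\lesssim(\rho')^{\delta-n+1}$.

By the definition of $Y$,
\[ \sum_Q\Leb\bigl(Y\cap\pr_V(\Lambda'\cap Q)\bigr)\lesssim\eta e^{\sigma t}. \]
The cubes whose term exceeds $\sqrt\eta\,e^{-(n-k)t}$ have total $\nu_x$-measure $O(\sqrt\eta)$. For each other cube, rescaling and uniform integrability give $\nu_x(\Lambda'\cap Q\cap\pr_V^{-1}Y)=o(1)\,e^{-\delta t}$ as $\eta\to0$. Thus $\int_Y\varrho_x\to0$ as $\eta,\rho'\to0$, uniformly in $x$ and $t$.

It remains to see that this forces $\Leb(Y)\to0$. Suppose $x_i\to x$, $Y_i\subseteq\pr_V(\Lambda_{x_i}\cap B_N(2))$ and $\int_{Y_i}\varrho_{x_i}\to0$. Then $\int_{Y_i}\varrho_x\to0$. The sets $Y_i$ lie in shrinking neighborhoods of the compact set $\pr_V(\Lambda_x\cap B_N(2))$, on which $\varrho_x>0$ almost everywhere. Hence $\Leb(Y_i)\to0$.
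\end{proof}

\subsection{Magnifying a slice}
Fix numbers $k-\kappa<\alpha_1<\alpha<k-1+\vartheta$.

\begin{lemma}\label{lem:seeds}
There is $\rho_0>0$ such that the following holds for every $\rho'>0$ and all sufficiently large $t$. If $y\in\Omega$ and $\Delta_0(y)\ge\rho'$, then $\Lambda_y\cap B(1)$ contains $e^{\alpha t}$ points $u$ that are $100e^{-t}$-separated and satisfy $\Delta_0(a_tuy)\ge\rho_0$.
\end{lemma}

\begin{proof}
Fix $\alpha'\in(\alpha,k-1+\vartheta)$ and a large $\ell$, and put $\rho_1=e^{-\ell}/4$. Lemma~\ref{lem:thick} gives $\gtrsim e^{(k-1+\vartheta)\ell}$ points $u\in\Lambda_y\cap B(1/2)$ that are $4e^{-\ell}$-separated.

Suppose that $\|a_\ell uS\|<\min(\rho_1,2\Delta_0(y))$, where $S=\{p=0\}$ bounds a hole of $y$. Then $\|S\|\le1$ and $|p(u)|<2e^{-\ell}\|p\|$. By \eqref{eq:finite} and \eqref{eq:sublevel}, this happens for only $O(e^{(k-\kappa_0)\ell})$ of our points. So if $\ell$ is large, at least $e^{\alpha'\ell}$ of them satisfy $\Delta_0(a_\ell uy)\ge\min(\rho_1,2\Delta_0(y))$. Iterate $\lfloor t/\ell\rfloor$ times, thin out the resulting set by a constant factor, and take $\rho_0=e^{-\ell}\rho_1$.
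\end{proof}

Call $y\in\Omega$ a \emph{seed} if $\Delta_0(y)\ge\rho_0$. Let $\cO(r)$ be the set of points of $\E$ within distance $r$ of a seed. Fix $r>0$ much smaller than $\rho_0$ and than the injectivity radius on $K$. By Lemma~\ref{lem:cross}, $\Lambda_x$ meets $B(1/2)$ for every $x\in\cO(10r)$. This stable intersection property plays a role like that of the recurrent compact sets of Moreira and Yoccoz \cite{MY}.

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
We may assume that $\sigma-\eps>\alpha$. It suffices to prove $Z_t(y)\gtrsim e^{(\sigma-\eps)(1-\eps)t}$. We shall choose a small $\iota$, then a large step length $j$, and then a large integer $J$.

By Lemma~\ref{lem:seeds}, each $x\in\cO(10r)$ admits $e^{\alpha j}$ points $u\in B(4)$, which are $100e^{-j}$-separated, such that $a_jux$ is a seed. Call $x$ \emph{rich} if it admits $e^{(\sigma-\eps)j}$ such points. For large $j$,
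\begin{equation}\label{eq:rich}
\Leb\{v\in V:|v|\le2r,\ vx\text{ is not rich}\}\le\iota\qquad(x\in\cO(r)).
\end{equation}
To see this, apply Lemma~\ref{lem:most} at a nearby point of $Nx\cap\Omega$, with $t=j-t_0$. Here $t_0$ is a fixed time after which Lemma~\ref{lem:seeds} leads from $\{\Delta_0\ge\rho'\}$ to a seed.

\smallskip
\emph{Step 1: a finite graph.} Let $r_1$ be much smaller than $r$, and independent of $j$ and $\iota$. Let $\mathcal B$ be the product of $B(r)$ with the ball of radius $r_1e^{-j}$ in $G$. Choose a maximal set of points $\xi\in\cO(r)$, called \emph{labels}, for which the sets $\mathcal B\xi$ are disjoint. By maximality, for each $x\in\cO(r)$ there is $u'\in B(2r)$ such that $u'x$ is within $Cr_1e^{-j}$ of a label, where $C$ is an absolute constant. We say that a point of $\E$ this close to $\xi$ \emph{has label} $\xi$.

A label $\xi$ is \emph{good} if there are $\lceil e^{(\sigma-\eps)j}\rceil$ points $u\in B(5)$, which are $100e^{-j}$-separated, with $a_ju\xi\in\cO(r/2)$. Otherwise it is \emph{bad}, and there are still $\lceil e^{\alpha j}\rceil$ such points. In either case fix a set of that many points. We call them the \emph{moves} of $\xi$, and write $\mathsf n(\xi)$ for their number.

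Suppose that $x$ has label $\xi$ and $u$ is a move of $\xi$. Then $a_jux=hz\,a_ju\xi$, where $z\in N$, $|z|\lesssim r_1$ and $\dist(h,e)\lesssim r_1e^{-j}$. So $a_jux\in\cO(r)$, and some point $x'=u'a_jux$ with $u'\in B(2r)$ has a label $\xi'$. Any triple $(\xi,u,\xi')$ arising in this way is an \emph{edge}. For an edge,
\[ \xi'=h'u''v\,a_ju\xi,\qquad u''\in B(3r),\quad v\in V,\ |v|\le r,\quad\dist(h',e)\lesssim r_1e^{-j}. \]
Fix $\xi$ and $u$. By comparison of volumes, each $e^{-j}$-ball of values of $v$ accounts for $O(1)$ labels $\xi'$. So there are $O(e^{(n-k)j})$ possible labels $\xi'$. If $v'a_ju\xi$ is rich for some $v'\in V$ with $|v'-v|\le r_1e^{-j}$, then $\xi'$ is good. By \eqref{eq:rich}, only $O(\iota e^{(n-k)j})$ of the possible labels are bad.

Give the edge $(\xi,u,\xi')$ the weight $e^{\alpha_1j}/\mathsf n(\xi)$, multiplied by $1/\iota$ if $\xi'$ is bad. The edges leaving any label then have total weight at most
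\[ \Theta=C_2\,e^{(n-k+\alpha_1)j}, \]
where $C_2\ge1$ is independent of $j$ and $\iota$. Now fix $\iota=(4C_2)^{-1/\eps}$. Fix $j$ so large that the above holds and all weights are at most $1$.

Choose representatives $g(\xi)$ of the labels in a bounded subset of $G$. Each edge determines a unique $\gamma\in\Gamma$ for which $a_jug(\xi)\gamma$ is close to $g(\xi')$. To a path in the graph we attach the product of these elements and the product of the weights.

\smallskip
\emph{Step 2: a potential.} Put $T=Jj$. For $\gamma\in\Gamma$, let $W(\gamma)$ be the maximum of $e^{-nT}$ and the weights of all paths with $J$ edges whose element is $\gamma^{\pm1}$. Define $\psi(g\Gamma)$ to be the maximum of $-n$ and of the numbers
\[ \frac1T\log W(\gamma^{-1}\gamma')-\bigl(\dist(a_{T/2}o,g\gamma o)-2j\bigr)_+-\bigl(\dist(a_{-T/2}o,g\gamma'o)-2j\bigr)_+ \]
for $\gamma,\gamma'\in\Gamma$. This is a potential. We estimate its pressure.

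For $x=g\Gamma\in K$ and $l_0=\lfloor t/T\rfloor-1$, Jensen's inequality gives
\[ e^{\Psi_t(x)}\le\frac1T\int_0^T\prod_{l=0}^{l_0-1}\exp\bigl(T\psi(a_{-s-lT-T/2}\,x)\bigr)\,ds. \]
For fixed $s$, choose $\gamma_l$ with $g\gamma_lo$ within $O(1)$ of $a_{s+lT}o$. The $l$-th factor is at most $W^+(\gamma_l^{-1}\gamma_{l+1})$. Here $W^+(\gamma)$ is the maximum of $W(\gamma'\gamma\gamma'')$ over $\gamma',\gamma''$ in a finite set that depends on $j$ but not on $J$. The sum of $W^+$ over the elements of displacement $T+O(1)$ is at most $C_j\Theta^J$, with $C_j$ independent of $J$.

If $x=za_ty$ with $y$ fixed and $z\in B_N(e^t)$, the increments $\gamma_l^{-1}\gamma_{l+1}$ confine $z$ to a set of measure $O_T(1)$. Hence $Z_t^N(y)\lesssim_T(C_j\Theta^J)^{t/T}$. Choose $J$ with $C_j\le2^J$. Then
\[ P(\psi)\le n-k+\alpha_1+j^{-1}\log(2C_2). \]
Since $\alpha_1>k-\kappa$, Proposition~\ref{prop:upper} gives a family $\cS$ such that, for this potential,
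\begin{equation}\label{eq:weighted}
Z_{Ij}(x)\lesssim e^{\alpha_1Ij}(3C_2)^I\,f_\cS(x)\qquad(x\in\E,\ I\ge1).
\end{equation}

\smallskip
\emph{Step 3: counting branches.} Let $y$ be as in the proposition. Pick $u_0\in\Lambda_y\cap B(1/2)$ and apply Lemma~\ref{lem:seeds} to $a_2u_0y$. We find a labelled point $x_0=a_{t_1}u_1y$, where $u_1\in B(3/4)$ and $t_1\ge4$ depends only on $\rho$. Thus $f_\cS(x_0)\lesssim_\rho1$.

Build a tree from $x_0$ by following every move, with one choice of $(x',\xi')$ for each. A branch $x_0,\dots,x_I$ ends at a point $x_I=ua_{Ij}x_0\in K_{1/2}$ with $u\in B(6e^{Ij})$. The separation of the moves ensures that distinct branches give $1$-separated values of $u$.

The geodesic segment defining $\Psi_{Ij}(x_I)$ passes, at intervals of length $j$, within $O(1)$ of the orbit points given by the edges of the branch. So for each block of $J$ consecutive edges there is a time interval of length $j$ on which $e^{T\psi}$ is at least the weight of the block. These intervals are disjoint and cover all but length $T$ of the segment. Each edge has weight at most $1$ and lies in at most $J$ blocks. Therefore
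\[ e^{\Psi_{Ij}(x_I)}\ge e^{-nT}\cdot(\text{weight of the branch}). \]

Choose a branch at random, by picking each move uniformly. Let $\mathsf b$ be the number of bad labels among those of $x_1,\dots,x_I$. The weight of a branch is its probability times $e^{\alpha_1Ij}\iota^{-\mathsf b}$. So \eqref{eq:weighted} gives
\[ \mathbb E[\iota^{-\mathsf b}]\lesssim_\rho(3C_2)^I,\qquad\text{and hence}\qquad\mathbb P(\mathsf b>\eps I)\lesssim_\rho(3/4)^I. \]
A branch with $\mathsf b\le\eps I$ has probability $\lesssim e^{-(\sigma-\eps)(1-\eps)Ij}$. For large $I$ these branches have total probability at least $1/2$, so there are $\gtrsim e^{(\sigma-\eps)(1-\eps)Ij}$ of them. Each contributes a disjoint ball of radius $1/2$ to the unweighted integral $Z_{t_1+Ij}(y)$. Intermediate times follow from $Z_{t-s}\ge e^{-ks}Z_t$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

The group $U$ acts properly on the complement of $\E$, so an ergodic measure there is carried by one closed orbit. Assume from now on that $\mu$ is carried by $\E$. By \cite{Burger,Roblin,Winter}, for a Zariski dense convex cocompact group every $N$-invariant Radon measure on $\E$ is a multiple of $\BR$. So we may assume that $U\ne N$. The set of singular points is $U$-invariant, hence null or conull.

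\smallskip
\emph{The non-singular case.} We apply Proposition~\ref{prop:core} with $\psi=0$ and $\beta=\sigma$. We have $\beta>k-\kappa$ by \eqref{eq:kappa}, and $\beta\ge\beta(U,0)$ by Proposition~\ref{prop:upper}. Almost every orbit meets $\Omega$, so (G1) follows from Lemma~\ref{lem:thick}. Since $a_{-s}K=K_{e^{-s}}$, condition (G2) follows from Lemma~\ref{lem:cross} and Proposition~\ref{prop:lower}.

Thus $\mu$ is invariant under a strictly larger subspace of $N$. It is still ergodic, and almost every point is still non-singular for the larger subspace. Repeating the argument, we find that $\mu$ is $N$-invariant. So $\mu$ is proportional to $\BR$.

\smallskip
\emph{The singular case.} Choose a special sphere $S$, of least possible dimension $i$, such that for a.e.\ $x=g\Gamma$ some member of $g\Gamma S$ is parallel to $U$. By \eqref{eq:finite}, applied to $a_{-s}x$ for large $s$, these members form a finite set. This set does not change along $U$-orbits, so it is almost surely constant. After translating $\mu$ by an element of $N$, we may assume that it contains $\widehat U\cup\{\infty\}$, where $\widehat U\supseteq U$ is a linear subspace.

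The stabilizer of this sphere in $G$ has identity component $G_1=H(\widehat U)\times\SO(n-i)$. By property (P) and ergodicity, $\mu$ is carried by a closed orbit $G_1x_0\cong G_1/\Gamma_1$. Let $\bar C$ be the closure of the projection of $\Gamma_1$ to $\SO(n-i)$. The natural map $G_1/\Gamma_1\to\SO(n-i)/\bar C$ is $U$-invariant, hence almost surely constant. After changing $x_0$ and conjugating $\bar C$, we conclude that $\mu$ is carried by the closed orbit $Lx_0$. Here $L=H(\widehat U)C$, and $C$ is the identity component of $\bar C$.

Let $\bar\Gamma$ be the projection of $\Gamma_1\cap L$ to $H(\widehat U)$. By local finiteness, it acts cocompactly on the intersection of $\widehat U\times(0,\infty)$ with the convex hull of $\Lambda_{x_0}$. So it is convex cocompact, with limit set $\Lambda_{x_0}\cap(\widehat U\cup\{\infty\})$. It is Zariski dense because $S$ is special. The projection of $\Gamma_1\cap L$ to $C$ is dense, and $H(\widehat U)$ has no non-trivial compact quotient. Hence $\Gamma_1\cap L$ is Zariski dense in $L$.

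Let $\bar\mu$ be the image of $\mu$ under the proper map $Lx_0\to H(\widehat U)/\bar\Gamma$. We claim that it is proportional to the Burger--Roblin measure. If $\widehat U=U$, this is the horospherical classification quoted above. Otherwise $i\ge2$, and the holes of $\bar\Gamma$ are traces of holes of $\Gamma$. So $\bar\Gamma$ has Fuchsian ends and $r_{\bar\Gamma}\ge r_\Gamma$. Special spheres of $\bar\Gamma$ correspond to special spheres of $\Gamma$ of dimension less than $i$. Thus $\bar\Gamma$ has property (P), and by the minimality of $i$, $\bar\mu$-almost every point is non-singular. The claim follows from the non-singular case.

Consequently $\int_Cc.\mu\,dc$ is proportional to $\BR_{Lx_0}$, which is $U$-ergodic \cite{LO}. For almost every $c$, the ergodic measure $c.\mu$ therefore gives full measure to the generic points of $\BR_{Lx_0}$, and so is proportional to it. Since $\BR_{Lx_0}$ is $C$-invariant, the same holds for $\mu$. \qed

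\section{Consequences of the Main Theorem}\label{sec:cons}

\subsection{Arithmetic groups}

\begin{proof}[Proof of Corollary~\ref{cor:arith}]
It suffices to verify property (P). This property is unaffected by passing to a subgroup of finite index, so we may assume that $\Gamma<\SO(q,\cO_F)$.

Let $S$ be special. The algebra of matrices commuting with the stabilizer of $S$ in $\Gamma$ is defined over $F$ and closed under adjoints. Choose a basis $T_1,\dots,T_l$ with entries in $\cO_F$. As in the proof of Lemma~\ref{lem:closing}, each $T_i$ is a scalar on $\langle S\rangle$. Taking adjoints shows that it preserves the definite space $S^\perp$. So the conjugates of $T_i$ by the stabilizer of $S$ in $G$ form a bounded set.

Suppose that $\gamma S$ ranges over a compact set of spheres, with $\gamma\in\Gamma$. Then the matrices $\gamma T_i\gamma^{-1}$ are bounded. Their other Galois conjugates are bounded as well, because the conjugate forms are definite. Being integral, they take finitely many values. The projection onto $S^\perp$ is a real linear combination of the $T_i$, so these values determine $\gamma S$. This proves (P).
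\end{proof}

\subsection{All unipotent subgroups}

\begin{proof}[Proof of Corollary~\ref{cor:all}]
We use the congruence construction of Millson \cite{Millson}. Let $F=\mathbb Q(\sqrt2)$ and $q=x_1^2+\dots+x_d^2-\sqrt2\,x_{d+1}^2$. Let $\Gamma_0<G$ be the principal congruence subgroup of an integer level $l\ge200$. It is a torsion-free cocompact lattice.

For $\gamma\in\Gamma_0$, the number $\langle\gamma e_1,e_1\rangle-1$ lies in $l\cO_F$, and its Galois conjugate has absolute value at most $2$. If it vanishes, then $\gamma e_1=e_1$, because the conjugate form is definite. Otherwise its absolute value is at least $l^2/2$. Hence distinct $\Gamma_0$-translates of the hyperplane $e_1^\perp$ are at distance at least $\cosh^{-1}(l^2/2-1)>10$.

Let $\Gamma$ be the stabilizer in $\Gamma_0$ of a component of the complement of these hyperplanes. It is arithmetic, Zariski dense and convex cocompact, with non-empty Fuchsian ends and $r_\Gamma>10$. It has property (P) by the previous proof, so Theorem~\ref{thm:main} applies to every non-trivial subspace of $N$.
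\end{proof}

\end{document}
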